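# Periodic points of birational surface maps in positive characteristic

Claude

*Autonomous unpublished manuscript*

*Including an asymptotic formula for the count without multiplicities*

## Preface

We start with two small computations for Hénon maps $f(x,y)=(y,P(y)-x)$, with $\deg P=d\geq2$, over an algebraically closed field.

**(a)** *The fixed scheme of $f^n$ has length $d^n$.*

> A fixed point of $f^n$ is a solution of $P(x_i)=x_{i-1}+x_{i+1}$ for $i\in\mathbf Z/n$. The leading terms $x_i^d$ are pairwise coprime, so the monomials with all exponents below $d$ form a basis of the coordinate ring.

**(b)** *In characteristic $p$, and for $P(y)=y^p+2y$, the map $f^n$ has $p^{\,n-|n|_p^{-1}}$ distinct fixed points.*

> The equations read $(x_i^p)_i=B(x_i)_i$, where $B=S^{-1}(S-1)^2$ and $S$ is the cyclic shift of $\mathbf F_p^n$. Split $\mathbf F_p^n$ into a part of dimension $|n|_p^{-1}$ on which $B$ is nilpotent and a part on which $B$ is invertible. On the first part the only solution is $0$, and on the second the equations are étale.

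The number in (a) is an intersection number. The number in (b) is the one that enters the Artin–Mazur zeta function, and it can be far smaller: when $n$ is a power of $p$, only the origin is left.

We could compute it because the map in (b) is an endomorphism of an algebraic group. For a map such as $(x,y)\mapsto(y,y^2+1-x)$ over $\overline{\mathbf F}_p$ there is no such structure, and we know of no earlier exponential lower bound for the number of distinct periodic points. This paper shows that the shape of (b) persists asymptotically for all birational surface maps with exponential degree growth.

## 1. Introduction

In this section, we state the results and compare them with earlier work.

### 1.1 Fixed points

Let $f$ be a birational self-map of a smooth projective surface $X$ over an algebraically closed field $K$. For an ample divisor $L$, put $\deg f^n=(f^n)^*L\cdot L$ and $\lambda=\lim(\deg f^n)^{1/n}$. We call $f$ *loxodromic* if $\lambda>1$.

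A periodic point is *regular* if $f$ is a local isomorphism at every point of its orbit. It is *isolated* if it is regular and is an isolated fixed point of every iterate that fixes it. Let $f_n$ be the number of isolated periodic points fixed by $f^n$, **each counted once**. A *Hénon map* is a composition of maps $(x,y)\mapsto(y,P(y)-ax)$ with $\deg P\geq2$ and $a\neq0$, viewed on $\mathbf P^2$.

What is the growth rate of $f_n$? The question goes back to Artin and Mazur [AM], and Li [Li] poses it for rational maps over arbitrary fields. For loxodromic surface maps, the following was known.

1. In characteristic zero, $f_n\sim\lambda^n$. This is due to Bedford, Lyubich and Smillie [BLS] for Hénon maps, and to Li [Li, Theorem B] in general. The proofs use complex pluripotential theory.
2. In every characteristic, $f_n=O(\lambda^n)$ [Li, Theorem A], and Xie [X1] proved that the periodic points are Zariski dense.
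3. In characteristic $p$, exact counts are available for maps that come from algebraic groups. See Bridy [Br] in dimension one, Byszewski and Cornelissen [ByC] for abelian varieties, and Byszewski, Cornelissen and Houben [BCH1, BCH2] for Kummer varieties and arbitrary algebraic groups.

The difficulty in characteristic $p$ lies in the multiplicities. Over $\overline{\mathbf F}_p$, all multipliers of regular periodic points are roots of unity, so each such point is a multiple fixed point of some iterate. By (b), a single point can absorb the whole intersection number. Our main result is the following.

**Theorem A** (= Theorems 6.1 and 6.2). *Let $f$ be a loxodromic birational self-map of a smooth projective surface over $\overline{\mathbf F}_p$. There exist an integer $m$ prime to $p$ and numbers $\kappa_n\in[0,1]$, depending only on $\gcd(n,m)$ and $|n|_p$, such that*
$$f_n=(\kappa_n+o(1))\,\lambda^n$$
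*as $n\to\infty$ with $\operatorname{ord}_p(n)$ bounded. There is an integer $n_0\geq1$ such that $\kappa_n>0$ for all multiples $n$ of $n_0$. If $f$ is an automorphism or a Hénon map, then $\kappa_n>0$ for all $n$.*

Both dependencies occur. In (b), we have $\kappa_n=p^{-|n|_p^{-1}}$. For $(x,y)\mapsto(x^2y,xy)$ in characteristic $2$, the formula for tori in [BCH2] gives $\kappa_n=1$ if $3\nmid n$, and $\kappa_n=|n|_2^2/16$ if $3\mid n$.

The proof attaches to $f$ an algebraic group of $r$-jets, whose cosets contain the jets of the iterates at almost all periodic points. This is a version of Zimmer's algebraic hull [Zi], and of a finite-order truncation of Malgrange's groupoid (see [CR]). We then show that almost the whole intersection number is carried by points whose jets are generic in their coset. For this we move the non-generic locus by an iterate of $f$ and put it on a hypersurface of small degree. This use of an auxiliary polynomial is in the spirit of Stepanov's method; compare Matsuzawa's work on greatest common divisors along orbits [Ma].

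### 1.2 Zeta function

Let $\zeta_f(z)=\exp\sum_{n\geq1}f_nz^n/n$. Specialisation gives the growth rate over any field.

**Theorem B** (= Theorem 7.1). *For a loxodromic birational surface map over any algebraically closed field,*
$$\limsup_{n\to\infty}\tfrac1n\log f_n=\log\lambda.$$
*Equivalently, $\zeta_f$ has radius of convergence $1/\lambda$. If the characteristic is $p$ and $f$ is an automorphism or a Hénon map, then $f_n\asymp\lambda^n$ for $n$ prime to $p$, and $f$ has orbits of every sufficiently large length prime to $p$.*

By (b), the upper limit need not be a limit, and lengths divisible by $p$ may be missing.

### 1.3 Orbit counting

Let $\pi_f(N)$ be the number of orbits of isolated periodic points of length at most $N$. The following analogue of Chebyshev's theorem was proved for endomorphisms of algebraic groups in [BCH2], where it is also shown that $N\pi_f(N)/\lambda^N$ need not converge.

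**Theorem C** (= Theorem 7.2). *In the situation of Theorem A, we have $\pi_f(N)\asymp\lambda^N/N$. If $N\to\infty$ in a fixed class modulo $m$, and $N$ converges in $\mathbf Z_p$ to an element outside $\mathbf Z_{\geq0}$, then*
$$\frac{N\pi_f(N)}{\lambda^N}\longrightarrow\sum_{i\geq0}\bigl(\lim\kappa_{N-i}\bigr)\lambda^{-i}.$$

### Leitfaden

Section 2 counts with multiplicities, Section 3 constructs the groups of jets, and Section 4 is a self-contained local lemma. They are combined in Section 5, from which Sections 6 and 7 follow.

### Notations and conventions

In Sections 2–6, $K=\overline{\mathbf F}_p$. Varieties are irreducible, and surfaces are smooth and projective. We write $\operatorname{Ind}$ for the indeterminacy locus and $\operatorname{Fix}$ for the fixed scheme. The letter $C$ denotes a constant that may change from line to line. It never depends on $n$, or on the auxiliary integer $k$ of Section 5.

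## 2. Preliminaries on birational maps

In this section, we collect known results and compute the number of periodic points with multiplicities.

### 2.1 Known results

**(R1)** (Diller–Favre [DF]; in arbitrary characteristic see [BC, §2 and Theorem B] and [X1, §2].) Call a loxodromic $f$ *algebraically stable* if the forward orbit of $\operatorname{Ind}(f^{-1})$ avoids $\operatorname{Ind}(f)$. This can be achieved in finitely many steps, each blowing up a minimal orbit segment that runs from $\operatorname{Ind}(f^{-1})$ to $\operatorname{Ind}(f)$. Then $(f^n)^*=(f^*)^n$ on $\operatorname{NS}(X)$, the number $\lambda$ is a simple eigenvalue with a nef eigenvector, and the other eigenvalues have modulus at most $1$.

On any model, $\deg f^{\pm n}\asymp\lambda^n$, and no iterate of $f$ leaves a nonconstant rational function invariant. If $X$ is not rational, its minimal model is an abelian, K3 or Enriques surface, on which birational maps are automorphisms.

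**(R2)** (Esnault–Srinivas [ES, Theorem 1.1].) The eigenvalues of an automorphism on the orthogonal complement of $\operatorname{NS}(X)$ in $\mathrm H^2(X,\mathbf Q_\ell(1))$ are roots of unity.

**(R3)** (Hrushovski; see [Va] and [X2, §7].) For a birational self-map of a variety over $\overline{\mathbf F}_p$, every dense open subset of the domain of definition contains an entire periodic orbit.

A *periodic curve* is an irreducible curve that contains a regular periodic point and is mapped to itself by an iterate. Birational self-maps of curves over $K$ have finite order. Hence a regular periodic point is isolated precisely if it lies on no periodic curve. The next lemma is a case of a theorem of Cantat [Ca].

**Lemma 2.1.** *A loxodromic map has only finitely many periodic curves.*

*Proof.* Resolve $f=\pi_1\pi_0^{-1}$. If $D$ is the sum of an orbit of periodic curves, then $\pi_0^*D-\pi_1^*D$ is supported on the finitely many curves contracted by $\pi_0$ or $\pi_1$. If there were infinitely many orbits, some nonzero integral combination $D$ of them would be numerically trivial and satisfy $\pi_0^*D=\pi_1^*D$. Over $K$, a multiple of $D$ is then the divisor of a function $u$. The quotient $(u\circ f)/u$ is constant, hence a root of unity. So a power of $u$ is invariant, contradicting (R1). ∎

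### 2.2 Finite extensions

We will need to work on finite covers. Let $\varphi$ be loxodromic on a surface $Y$, with dynamical degree $\lambda$, and let $\Pi$ be a finite group of birational maps normalised by $\varphi$. Fix $e\geq1$ such that $\varphi^e$ centralises $\Pi$. Then $g^{e|\Pi|}=\varphi^{ne|\Pi|}$ for all $g\in\Pi\varphi^n$.

Call $Y$ *stable* if $\Pi$ acts by automorphisms, and either $\varphi$ is an automorphism, or $Y$ is rational and $\varphi$ is algebraically stable.

Stable models exist. If $Y$ is not rational, take the minimal model. Otherwise, start from a model on which $\Pi$ acts by automorphisms. The minimal orbit segments in (R1) are pairwise disjoint and their union is $\Pi$-invariant, so we may blow them all up at once, and repeat.

**Lemma 2.2.** *Suppose that $\Pi$ acts by automorphisms, and let $Z\subsetneq Y$ be closed. For $g\in\Pi\varphi^n$, the number of regular periodic points that are isolated in $\operatorname{Fix}(g)$, and whose orbit under $\langle\Pi,\varphi\rangle$ meets $Z$, is $O(n\lambda^{n/2})$.*

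*Proof.* Such an orbit has at most $n|\Pi|$ points, each fixed by a conjugate of $g$. It therefore suffices to bound by $O(\lambda^{n/2})$ the number of such points on one irreducible curve $E$. Write $g=\gamma\varphi^{n_1+n_2}$ with $|n_1-n_2|\leq1$. The points in question satisfy $\varphi^{n_1}(y)=\varphi^{-n_2}\gamma^{-1}(y)$. The two sides define maps of degree $O(\lambda^{n/2})$ from $E$ to $Y\subset\mathbf P^M$. If these maps are equal, $E$ contains no isolated fixed point. Otherwise they agree at $O(\lambda^{n/2})$ points. ∎

### 2.3 Counting with multiplicities

The following is the argument of Shub and Sullivan [SS].

**Lemma 2.3.** *Let $\varphi$ be a morphism from an open subset of $Y$ to itself, and let $y$ be a periodic point.*

1. *If $\varphi(y)=y$, and $1+A+\dots+A^{j-1}$ is invertible for $A=d\varphi_y$, then $\operatorname{Fix}(\varphi^j)=\operatorname{Fix}(\varphi)$ near $y$.*
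2. *For each $a\geq0$ there is an $N\geq1$ such that $\operatorname{Fix}(\varphi^n)\subseteq\operatorname{Fix}(\varphi^N)$ near $y$ whenever $\operatorname{ord}_p(n)\leq a$.*

*Proof.* Let $x$ be local coordinates, and let $I$ be the ideal generated by $x\circ\varphi-x$. Telescoping gives
$$x\circ\varphi^j-x\equiv(1+A+\dots+A^{j-1})(x\circ\varphi-x)\pmod{\mathfrak mI},$$
and (1) follows from Nakayama's lemma.

For (2), choose $N$ divisible by $p^a$ such that $\varphi^N$ fixes $y$ with eigenvalues in $\{0,1\}$. Then $\operatorname{lcm}(n,N)=Nj$ with $p\nmid j$, and (1) applies to $\varphi^N$. ∎

The ideal of $\operatorname{Fix}(g)$ at a point $y$ is the product of a principal ideal and an ideal $\mathcal R_y$ of finite colength, which is generated by two elements. Write $i_y(g)$ for this colength. At an isolated fixed point, it is the usual multiplicity. Formulas of the next kind appear in [IU] and [Li].

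**Proposition 2.4.** *Let $Y$ be stable and $g\in\Pi\varphi^n$. As $n\to\infty$ with $\operatorname{ord}_p(n)$ bounded,*
$$\sum_y i_y(g)=(1+o(1))\lambda^n,$$
*where $y$ runs over the regular periodic points fixed by $g$.*

*Proof.* Let $\Gamma$ be the graph of $g$ and $\Delta$ the diagonal.

*Step 1: the Lefschetz number.* The group $\Pi$ fixes the nef eigenvector in (R1), so the trace of $g$ on $\operatorname{NS}(Y)$ is $(1+o(1))\lambda^n$. By (R2), the remaining eigenvalues of $\varphi$ on even cohomology are roots of unity. Odd cohomology vanishes unless $Y$ is birational to an abelian surface. On an abelian surface, $\bigwedge^2\mathrm H^1=\mathrm H^2$ has just one eigenvalue outside the unit disc, which forces the eigenvalues on $\mathrm H^1$ and $\mathrm H^3$ to have modulus $\lambda^{\pm1/2}$. Hence $\Gamma\cdot\Delta=(1+o(1))\lambda^n$.

*Step 2: the intersection scheme.* Let $I^-$ be the forward orbit of $\operatorname{Ind}(\varphi^{-1})$, and $I^+$ the backward orbit of $\operatorname{Ind}(\varphi)$. These sets are $\Pi$-invariant, disjoint by stability, and finite because everything is defined over a finite field. The map $\varphi$ is a self-morphism of $Y\setminus I^+$, and $\varphi^{-1}$ is a self-morphism of $Y\setminus I^-$.

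Thus $\Gamma$ is smooth along $\Delta$. The scheme $\Gamma\cap\Delta$ equals $\operatorname{Fix}(g)$ away from $I^+$, and $\operatorname{Fix}(g^{-1})$ away from $I^-$. Its points outside $I^+\cup I^-$ are exactly the regular ones. Let $D$ be its divisorial part, and $\mathcal N$ the normal bundle of $\Gamma$. By [Fu, Propositions 6.1(a) and 9.2],
$$\Gamma\cdot\Delta=c_1(\mathcal N)\cdot D-D^2+\sum_{y\in\Gamma\cap\Delta}i_y .$$

*Step 3: the extra terms.* Fix a point $y\notin I^+$ and write $g=\gamma\varphi^n$. Since a fixed power of $g$ is an iterate of $\varphi$, Lemma 2.3(2) gives an $N$ with $\operatorname{Fix}(g)\subseteq\operatorname{Fix}(\varphi^N)$ near $y$. There, $\operatorname{Fix}(g)=\operatorname{Fix}(\varphi^N)\cap\operatorname{Fix}(\gamma\varphi^{n'})$, where $n'$ is the residue of $n$ modulo $N$. So only finitely many germs occur at $y$. For $y\in I^+$, argue with inverses.

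Apply this to the points of $I^\pm$, and to one point on each periodic curve. It follows that the points of $I^\pm$ contribute $O(1)$, and that $D$ ranges over a finite set.

Finally, let $E$ be a component of $D$. The tangent bundle of the second factor maps to $\mathcal N|_E$. This map is an isomorphism away from $I^+$, and at the points of $I^+$ its determinant is the Jacobian of $g^{-1}$. By the chain rule, this Jacobian is a product of $O(n)$ factors. Each factor is a fixed Jacobian restricted to one of the finitely many periodic curves, none of which is contracted. Hence $c_1(\mathcal N)\cdot E=O(n)$. ∎

## 3. Hulls

In this section, we construct the algebraic groups that constrain the jets of a loxodromic map $f$ at its periodic points.

### 3.1 Frames and multiplicities

Fix $r\geq1$, and let $O_r=\operatorname{Spec}K[\varepsilon_1,\varepsilon_2]/(\varepsilon)^{r+1}$. A *frame* at $x\in X$ is an isomorphism from $O_r$ to the $r$-th infinitesimal neighbourhood of $x$. The frames form a principal bundle $P=P_r\to X$ for the right action of the group $G=G_r$ of $K$-automorphisms of $O_r$. This group is an extension of $G_1=\mathrm{GL}_2$ by a connected unipotent group, and all its elements have finite order. Wherever $f$ is a local isomorphism, it acts on $P$ and commutes with $G$.

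For $u\in G$, let $\mu(u)$ be the length of the fixed scheme of $u$ in $O_r$. This is an upper semicontinuous class function, and it depends only on the group $\langle u\rangle$.

Suppose that $f^nq=qu$ for a frame $q$ at $x$, and let $I$ be the ideal of $\operatorname{Fix}(f^n)$ at $x$. Then $\mu(u)$ is the colength of $I+\mathfrak m^{r+1}$. If $\mu(u)\leq r$, then $\mathfrak m^r\subseteq I+\mathfrak m^{r+1}$, so $\mathfrak m^r\subseteq I$ and $x$ has multiplicity $\mu(u)$. If $\mu(u)>r$, then $I$ has colength greater than $r$.

### 3.2 Definition and uniqueness

Call a closed subvariety of $P$ *admissible* if it dominates $X$ and is mapped birationally to itself by an iterate of $f$. A *hull* is a minimal admissible subvariety. Since $P$ is admissible, hulls exist.

**Lemma 3.1.** *Let $Q$ be a hull, with stabiliser $H=\{u\in G:Qu=Q\}$. Every hull is a $G$-translate of $Q$, and the general fibre of $Q\to X$ is a single $H$-orbit.*

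*Proof.* Let $Q'$ be a hull, and let $Z$ be a component of $Q\times_XQ'$ that dominates $X$. Some iterate $f^N$ preserves $Q$, $Q'$ and $Z$. Map $Z$ to $X\times G$ by sending a pair of frames $(q,qu)$ at $x$ to $(x,u)$. The closure of the image is invariant under $f^N\times\mathrm{id}$.

Its ideal in $K(X)\otimes K[G]$ is therefore stable under $f^N\otimes1$, and a reduced echelon basis of this ideal over $K(X)$ is fixed. By (R1), such a basis has coefficients in $K$. So the closure of the image is a product $X\times T$.

For general $u\in T$, the $f^N$-invariant set $Qu\cap Q'$ thus dominates $X$, and $Qu=Q'$ by minimality. This is a closed condition, so it holds for all $u\in T$. Taking $Q'=Q$ gives the second assertion. ∎

In particular, $f(Q)=Qh$ for some $h\in G$. Comparing stabilisers shows that $h$ normalises $H$, and we have $f^n(Q)=Qh^n$ for all $n$. The *period* of $Q$ is the order of $h$ modulo $H$.

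### 3.3 Varying the order

Fix a hull $Q_1\subseteq P_1$. For each $r$, choose a hull $Q_r$ inside the preimage of $Q_1$ in $P_r$. Denote the stabilisers by $H_r$ and the periods by $\varpi_r$, and let $m$ be the prime-to-$p$ part of $\varpi_1$. It is essential that the open set in the next lemma does not depend on $r$.

**Lemma 3.2.**

1. *Each $\varpi_r$ divides $mp^b$ for some $b$.*
2. *There is a dense open set $U_1\subseteq X$ such that, for every $r$, the fibre of $Q_r$ over every isolated periodic point in $U_1$ is a single $H_r$-orbit.*

*Proof.* Let $\rho\colon G_r\to G_1$ be the projection. By minimality, $Q_r$ dominates $Q_1$. Comparing general fibres gives $\rho(H_r)=H_1$. Hence $f^{\varpi_1}(Q_r)=Q_ru$ for some $u\in\ker\rho$. This element has $p$-power order, which proves (1).

For (2), put $\Sigma_r=Q_r/H_r\subseteq P_r/H_r$, and choose $U_1$ so that $\Sigma_1\to X$ is finite over $U_1$. The map $P_r/H_r\to P_1/H_1$ is a bundle with fibre $\rho^{-1}(H_1)/H_r$. This fibre is homogeneous under the unipotent group $\ker\rho$, hence affine. So $\Sigma_r\to X$ is affine over $U_1$. By Lemma 3.1, it is also generically radicial.

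Let $x\in U_1$ be an isolated periodic point, and let $A$ be the coordinate ring of $\Sigma_r$ over an affine neighbourhood of $x$. For large $b$, we have $a^{p^b}\in K(X)$ for all $a\in A$. If all these functions are regular at $x$, then $\Sigma_r\to X$ is finite and radicial near $x$, and its fibre over $x$ is one point, as required.

Otherwise, one of these functions has a polar curve through $x$, and the fibre of $\Sigma_r$ over a general point of that curve is empty. Only finitely many curves have this property. Those through $x$ are permuted by any iterate that fixes $x$ and preserves $Q_r$. So $x$ lies on a periodic curve, a contradiction. ∎

### 3.4 Making the stabiliser connected

Let $Q$, $H$ and $h$ be as above, with $H^0$ the identity component of $H$. Let $Y$ be a surface whose function field is the separable algebraic closure of $K(X)$ in $K(Q)$. The general fibres of $Q\dashrightarrow Y$ are irreducible, so they are the $H^0$-orbits. Thus $Y\dashrightarrow X$ is a Galois cover with group $\Pi\cong H/H^0$.

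For $u\in Hh^n$, the map $q\mapsto f^n(q)u^{-1}$ preserves $Q$. It induces a lift $g$ of $f^n$ to $Y$, which depends only on the coset $c(g)=uH^0$. Let $\varphi$ be the lift of $f$ given by $h$. It normalises $\Pi$ and has dynamical degree $\lambda$. The map $g\mapsto c(g)$ is a bijection from $\Pi\varphi^n$ to the set of cosets of $H^0$ in $Hh^n$.

The cover is generically étale, so the frame bundle of $Y$ is birational to $P\times_XY$. The graph of $Q\dashrightarrow Y$ thus defines a subvariety $\widetilde Q$ of that bundle, birational to $Q$. It is a hull for $\varphi$, its stabiliser is $H^0$, and by construction
$$g(\widetilde Q)=\widetilde Q\,c(g).\tag{3.1}$$

## 4. A local estimate

In this section, we show that a map which is very small along an arc, and whose jet along that arc is not too degenerate, has a zero of bounded multiplicity. This is a non-archimedean form of Rouché's theorem. Over $\mathbf C$, similar estimates come from the multiplicity operators of [BN].

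**Lemma 4.1.** *Let $\Phi=(\Phi_1,\Phi_2)$ be a pair of elements of the maximal ideal of $K[\![x_1,x_2]\!]$. Let $\xi\in(tK[\![t]\!])^2$ and put $F(\varepsilon)=\Phi(\xi+\varepsilon)$. Let $s\geq0$ and $\rho=(r+1)(s+1)$. Suppose that $F(0)\equiv0\pmod{t^\rho}$, and that*
$$t^s(\varepsilon)^r\subseteq(F_1,F_2)+(\varepsilon)^{r+1}+(t^\rho)\quad\text{in }K[\![t,\varepsilon_1,\varepsilon_2]\!].$$
*Then $(\Phi_1,\Phi_2)$ has colength at most $r^2$.*

*Proof.* Substitute $\varepsilon=t^{s+1}z$ and introduce a further variable $\tau$. Let $S$ be the quotient of $K[\tau,z_1,z_2][\![t]\!]$ by the two components of $F(t^{s+1}z)-\tau F(0)$, taken modulo $t$-power torsion.

The hypotheses give $t^{\rho-1}(z)^r\subseteq t^\rho S$, hence $(z)^r\subseteq tS$. By completeness, $S$ is generated over $K[\tau][\![t]\!]$ by the monomials in $z$ of degree less than $r$. There are at most $r^2$ of them.

Put $\Bbbk=K(\!(t)\!)$. Then $S[1/t]$ is finite over the Tate algebra $\Bbbk\langle\tau\rangle$. It is cut out of $\Bbbk\langle\tau,z\rangle$ by two equations, which have the solution $\tau=1$, $z=0$. So it has dimension at least one, and its spectrum surjects onto that of $\Bbbk\langle\tau\rangle$. The fibre at $\tau=0$ is therefore a nonzero algebra
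$$\Bbbk\langle z\rangle/\bigl(\Phi(\xi+t^{s+1}z)\bigr)$$
of dimension at most $r^2$ over $\Bbbk$.

Choose a point $z_0$ of it, and put $x_0=\xi+t^{s+1}z_0$. Write $\Phi=d\,\Phi'$, where $(\Phi_1',\Phi_2')$ has finite colength. We cannot have $d(x_0)=0$, since the fibre is finite. Hence $\Phi'(x_0)=0$, which forces $x_0=0$. So $d$ is a unit, and the colength of $(\Phi_1,\Phi_2)$ is the length of the fibre at $z_0$. ∎

## 5. Most periodic points have the generic multiplicity

In this section, we count the distinct fixed points of the lifts constructed in §3.4.

Take $Y$ stable. To lighten the notation, write $P$ for the frame bundle of $Y$, $Q$ for $\widetilde Q$, and $H$ for the connected group $H^0$. Only finitely many cosets $c=c(g)$ occur. Put $\mu(c)=\min_{u\in c}\mu(u)$.

**Proposition 5.1.** *Let $g\in\Pi\varphi^n$ and $c=c(g)$, and let $n\to\infty$ with $\operatorname{ord}_p(n)$ bounded. The number of isolated periodic points fixed by $g$ is*

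- *equal to $\lambda^n/\mu(c)+o(\lambda^n)$ if $\mu(c)\leq r$;*
- *at most $\lambda^n/r+o(\lambda^n)$ if $\mu(c)>r$.*

We may fix $c$ throughout the proof.

### 5.1 The variety of jets

A *jet* from $y$ to $y'$ is a $G$-equivariant map $P_y\to P_{y'}$. The jets form a variety $J$, affine over $Y\times Y$. We write $jg(y)$ for the jet of $g$ at $y$. The function $\mu$ is defined on jets from a point to itself.

Let $U\subseteq Y$ be the largest open set over which $Q\to Y$ is flat with every fibre a single $H$-orbit. It is dense by Lemma 3.1. By (3.1), an element of $\langle\Pi,\varphi\rangle$ preserves $U$ wherever it is a local isomorphism.

Consider the jets $\sigma$ between points $y,y'\in U$ that satisfy $\sigma(Q_y)=Q_{y'}c$. This set is closed over $U\times U$. Indeed, its complement is the image of the open set $\{(q,\sigma):\sigma q\notin Qc\}$ under the flat projection to $J$. It is also an image of $Q|_U\times Q|_U$, hence irreducible. Let $\mathcal G_c$ be its closure in $J$. Then
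$$\dim\mathcal G_c=\dim H+4,$$
and $\mathcal G_c$ contains $jg(y)$ whenever $c(g)=c$ and $g$ is a local isomorphism at $y$.

The fibre of $\mathcal G_c$ over $(y,y)$, for $y\in U$, is identified with $c$ by any frame in $Q_y$. Let $W$ be the closure of the set of jets in these fibres with $\mu>\mu(c)$. That set is the image of $Q|_U\times\{u\in c:\mu(u)>\mu(c)\}$, and $c$ is irreducible. So every component of $W$ dominates the diagonal, and has dimension at most $\dim H+1$.

Call a regular periodic point $y$ fixed by $g$ *ordinary* if $y\in U$ and $jg(y)\notin W$. If $\mu(c)\leq r$, an ordinary point is isolated in $\operatorname{Fix}(g)$ and has multiplicity $\mu(c)$.

### 5.2 The graphs are generic

**Lemma 5.2.** *A proper closed subset of $\mathcal G_c$ contains the image of $jg$ for only finitely many $g$ with $c(g)=c$.*

*Proof.* Otherwise, there is a subvariety $\mathcal S\subsetneq\mathcal G_c$ that is the closure of the union of infinitely many such images. It is invariant under conjugation by the central element $\varphi^e$. Its image in $Y\times Y$ contains infinitely many graphs, and so has dimension at least $3$.

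By (R3) and Lemma 2.1, we can choose $\sigma\in\mathcal S$ whose source $y$ and target $y'$ are isolated periodic points. We can also take $\sigma$ general enough that the fibres of $\mathcal S$ over $y$ and over $(y,y')$ have dimension $\dim\mathcal S-2$ and at most $\dim\mathcal S-3$ at $\sigma$, respectively.

Evaluation at a frame $q\in P_y$ identifies the fibre of $\mathcal S$ over $y$ with a closed subset of $P$. Choose a multiple $N$ of $e$ such that $\varphi^N$ fixes $q$ and $y'$. Then $\varphi^N$ permutes the components of this subset that meet $P_{y'}$. Let $E$ be a component through $\sigma q$.

The closure of the image of $E$ in $Y$ is periodic, has positive dimension, and contains $y'$. Since $y'$ lies on no periodic curve, $E$ dominates $Y$. Thus $E$ is admissible, and Lemma 3.1 gives
$$\dim\mathcal S-2=\dim E\geq\dim Q=\dim H+2.$$
This contradicts $\mathcal S\neq\mathcal G_c$. ∎

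### 5.3 The auxiliary form

Choose a very ample divisor $L$ on $Y$ whose class is $\Pi-$invariant. Since $J\to Y\times Y$ is affine, we may replace $L$ by a multiple and fix an immersion $J\subseteq\mathbf P^M$ by sections of the pullback of $L\boxtimes L$.

Let $V\subseteq Y$ be an affine open set on which $L$ is trivial and which has étale coordinates. These identify $J|_{V\times V}$ with $V\times V\times G$, and on this set the immersion is given by fixed polynomials without a common zero. A jet of $\varphi^j$ becomes a matrix $A_j$ of rational functions. By the chain rule, $A_j$ is a product of $|j|$ fixed matrices, composed with successive iterates.

For $k\geq1$, define $T_k(\sigma)=\varphi^{-k}\sigma\varphi^{-k}$ and $c'=c(\varphi)^{-k}c\,c(\varphi)^{-k}$. If $y$ is a regular periodic point, then near $y$,
$$T_k\circ jg=jg'\circ\varphi^k,\qquad\text{where }g'=\varphi^{-k}g\varphi^{-k}\in\Pi\varphi^{n-2k}\text{ and }c(g')=c'.\tag{5.1}$$

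**Lemma 5.3.** *For every $k$, there is a form $\psi_k$ on $\mathbf P^M$ of degree at most $C\lambda^{2k/3}$ that vanishes on $T_k(W)$ but not identically on $\mathcal G_{c'}$.*

*Proof.* Forms of degree $\delta$ restrict to a space of dimension at least $\delta^{\dim H+4}/(\dim H+4)!$ on $\mathcal G_{c'}$. It suffices to show that on $T_k(W')$, for each component $W'$ of $W$, they restrict to a space of dimension at most $C\lambda^{2k}\delta^{\dim H+1}$.

Since $W'$ dominates the diagonal, we may compute in the chart, where
$$T_k(y,y,A)=\bigl(\varphi^k(y),\ \varphi^{-k}(y),\ A_{-k}(y)\,A\,A_k(y)^{-1}\bigr).$$
The polar divisor of a fixed function composed with $\varphi^j$ has degree $O(\lambda^{|j|})$. So the coordinates of $\varphi^{\pm k}$, and those of $A_{\pm k}$ and their inverses, have poles bounded by a divisor $E_k$ of degree $O(\lambda^k)$. A form of degree $\delta$ therefore pulls back to a polynomial of degree at most $C\delta$ in the coordinates of $G$, whose coefficients have poles bounded by $C\delta E_k$.

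By Noether normalisation, over some affine open $V'\subseteq V$ the coordinate ring of $W'$ is a finite module over a polynomial ring $\mathcal O(V')[u_1,\dots,u_w]$, with $w\leq\dim H-1$. Fix module generators $v_i$. Multiplication by each coordinate of $G$ acts on them by a fixed matrix of polynomials.

Our pulled-back forms thus lie in the span of the products $v_i\cdot u^\alpha\cdot a$. Here $|\alpha|\leq C\delta$, and $a$ has poles bounded by a single divisor $D$ with $D\cdot L\leq C\delta\lambda^k$. Restricting successively to a hyperplane section gives $h^0(D)\leq(D\cdot L+1)^2$. So this span has dimension at most $C\delta^w(\delta\lambda^k)^2$, as required. ∎

### 5.4 Points that are not ordinary

Assume that $\mu(c)\leq r$. Let $y$ be a regular periodic point fixed by $g$, and let $\eta\colon\operatorname{Spec}K[\![t]\!]\to Y$ be an arc centred at $y$. We consider three orders of vanishing along $\eta$:

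- $\nu_\eta$, the order of the ideal of $\operatorname{Fix}(g)$;
- $\omega_\eta$, the order of the pullback under $jg$ of the ideal of $W$;
- $\beta_\eta$, the order of the ideal of $Y\setminus U$.

If $y$ is not ordinary, then $\omega_\eta+\beta_\eta\geq1$.

**Lemma 5.4.** *There is a constant $C$, independent of $g$, $y$ and $\eta$, with the following property. If $y$ is not ordinary, then either $y$ is isolated in $\operatorname{Fix}(g)$ with multiplicity at most $r^2$, or $\nu_\eta\leq C(\omega_\eta+\beta_\eta)$.*

*Proof.* Cover $Y$ by finitely many charts $V$ as in §5.3, and work in one containing $y$. Let $R$ be the coordinate ring of $\mathcal G_c|_{V\times V}$. Let $\mathfrak d,\mathfrak w,\mathfrak b\subseteq R$ be the ideals given by the diagonal, by $W$, and by the condition that the source lies outside $U$. Write $A$ for the universal jet, and put $F_A=A(\varepsilon)-\varepsilon$.

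The module $(R/\sqrt{\mathfrak d})[\varepsilon]/\bigl(F_A,(\varepsilon)^{r+1}\bigr)$ has constant fibre dimension $\mu(c)$ outside the zero set of $\mathfrak{wb}$. The base is reduced, so the module is locally free there. The monomials of degree $r$ vanish in each of these fibres, because $\mu(c)\leq r$. So they are killed by a power of $\mathfrak{wb}$. We can therefore choose $b$ such that $(\sqrt{\mathfrak d})^{\,b}\subseteq\mathfrak d$ and
$$(\mathfrak{wb})^b(\varepsilon)^r\subseteq(F_A)+(\varepsilon)^{r+1}+\sqrt{\mathfrak d}\,R[\varepsilon].$$

Pull this back along $jg\circ\eta$, and put $s=b(\omega_\eta+\beta_\eta)$, which we may assume to be finite. We obtain
$$t^s(\varepsilon)^r\subseteq(F_A)+(\varepsilon)^{r+1}+(t^{\lceil\nu_\eta/b\rceil}).$$

Let $x$ be the étale coordinates, normalised to vanish at $y$. Put $\Phi=x\circ g-x$ and $\xi=x\circ\eta$. Then $F(\varepsilon)=\Phi(\xi+\varepsilon)$ is congruent to $F(0)+F_A$ modulo $(\varepsilon)^{r+1}$, and $F(0)$ has order $\nu_\eta$. If $\nu_\eta\geq b(r+1)(s+1)$, Lemma 4.1 gives the first alternative. Otherwise the second holds, since $s\geq1$. ∎

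### 5.5 Proof of Proposition 5.1

By Lemma 2.2, we may ignore points outside $U$ when counting distinct points. If $\mu(c)>r$, every remaining isolated fixed point has multiplicity greater than $r$, and Proposition 2.4 gives the result.

Suppose that $\mu(c)\leq r$. By Proposition 2.4 and Lemma 2.2, it suffices to prove that
$$\sum_{y\text{ regular, not ordinary}}i_y(g)=o(\lambda^n).\tag{5.2}$$

*Step 1: a curve through the fixed points.* Fix $k$. By Lemma 5.2, for large $n$ the form $\psi_k$ does not vanish identically on the image of $jg'$.

Let $\pi_0\colon Y_n\to Y$ resolve $\varphi,\dots,\varphi^n$, and be an isomorphism near the regular periodic points. Put $\pi_j=\varphi^j\pi_0$ and $L_j=\pi_j^*L$. These classes are nef, and $L_i\cdot L_j\leq C\lambda^{|i-j|}$.

The sections of $L\boxtimes L$ that vanish on the diagonal generate its ideal. Pull them back to $Y_n$ by $(\pi_0,g\pi_0)$, and let $B=\sum m_EE$ be the moving part of a general member of the resulting linear system. Then
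$$B\cdot L_j\leq(L_0+L_n)\cdot L_j\leq C(\lambda^j+\lambda^{n-j}).\tag{5.3}$$

By generality, no component $E$ of $B$ lies in any prescribed proper closed subset of $Y_n$. We prescribe the zeros of $\psi_k\circ jg'\circ\pi_k$, together with the preimages under all $\pi_j$ of the finitely many fixed curves used below.

At a regular periodic point $y$ fixed by $g$, the local equation of $B$ lies in $\mathcal R_y$. Intersecting $B$ with a general element of $\mathcal R_y$ gives $i_y(g)\leq\sum_\eta m_\eta\nu_\eta$. Here $\eta$ runs over the branches of $B$ at $y$, and $m_\eta$ is the multiplicity of the corresponding component. If $i_y(g)>0$, there is at least one branch. So in both alternatives of Lemma 5.4, a point that is not ordinary satisfies
$$i_y(g)\leq C\sum_\eta m_\eta(\omega_\eta+\beta_\eta).\tag{5.4}$$

*Step 2: the sum of the $\beta_\eta$.* Fix a curve $\Xi\supseteq Y\setminus U$, and put $j=\lfloor n/2\rfloor$. Near $y$, the map $\varphi^j$ is an isomorphism that preserves $U$. Hence $\beta_\eta\leq\operatorname{ord}_\eta\pi_j^*\Xi$. Summing over all points and branches, and using (5.3), we get
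$$\sum m_\eta\beta_\eta\leq B\cdot\pi_j^*\Xi\leq C\,B\cdot L_j\leq C\lambda^{n/2}.$$

*Step 3: the sum of the $\omega_\eta$.* Near $jg(y)$, the map $T_k$ is regular and $\psi_k\circ T_k$ vanishes on $W$. By (5.1), $\omega_\eta$ is at most the order along $\eta$ of $\psi_k\circ jg'\circ\pi_k$.

On a component $E$ of $B$, the sum of these orders is at most $\deg\psi_k$ times the degree of the map $jg'\circ\pi_k\colon E\dashrightarrow\mathbf P^M$. In the chart of §5.3, this map is given by fixed polynomials in the coordinates of the source, the target and the matrix of the jet. The source and target are fixed functions of $\pi_k$ and $\pi_{n-k}$. The matrix is a product with one factor for each $j\in[k,n-k]$, and that factor is one of finitely many fixed matrices composed with $\pi_j$.

A fixed function composed with $\pi_j$ has at most $C\,E\cdot L_j$ poles on $E$. So the degree of the map is at most $C\sum_{j=k}^{n-k}E\cdot L_j$. By (5.3) and Lemma 5.3,
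$$\sum m_\eta\omega_\eta\leq C\lambda^{2k/3}\sum_{j=k}^{n-k}(\lambda^j+\lambda^{n-j})\leq C\lambda^{n-k/3}.$$

By (5.4), the left side of (5.2) is at most $C\lambda^{n-k/3}+C\lambda^{n/2}$ once $n$ is large in terms of $k$. Since $C$ does not depend on $k$, this proves (5.2). ∎

## 6. The asymptotic formula

In this section, we return to $f$ and let the order $r$ tend to infinity. We use the hulls $Q_r$ and the integer $m$ of §3.3.

### 6.1 Existence of the limit

Write $f(Q_r)=Q_rh_r$, and define
$$\kappa_n^{(r)}=\frac1{[H_r:H_r^0]}\sum_c\frac1{\mu(c)},$$
where $c$ runs over the cosets of $H_r^0$ in $H_rh_r^n$ with $\mu(c)\leq r$.

**Theorem 6.1.** *There are numbers $\kappa_n\in[0,1]$, depending only on $\gcd(n,m)$ and $|n|_p$, such that $f_n=(\kappa_n+o(1))\lambda^n$ as $n\to\infty$ with $\operatorname{ord}_p(n)$ bounded. For all $r$ and $n$,*
$$\kappa_n^{(r)}\leq\kappa_n\leq\kappa_n^{(r)}+1/r.$$

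*Proof.* Fix $r$, and take the cover $Y$ of §3.4. Choose dense open sets $X^\circ$ and $Y^\circ$ such that $Y^\circ\to X^\circ$ is a $\Pi$-torsor, the maps $f$ and $\varphi$ are local isomorphisms on them, and they meet no periodic curve. By Lemma 2.2, we may restrict to orbits inside these sets.

A fixed point of $f^n$ has $|\Pi|$ preimages, and each is fixed by exactly one $g\in\Pi\varphi^n$. Proposition 5.1 therefore gives
$$\kappa_n^{(r)}+o(1)\leq f_n/\lambda^n\leq\kappa_n^{(r)}+1/r+o(1).\tag{6.1}$$

We claim that $\kappa^{(r)}$ is a gcd sequence in the sense of [BCH2]; more precisely, that $\kappa_n^{(r)}$ depends only on $\gcd(n,\varpi_r)$. It clearly depends only on $n$ modulo $\varpi_r$.

In each coset $c$ of the finite group $\langle H_r,h_r\rangle/H_r^0$, choose $u_c$ with $\mu(u_c)=\mu(c)$. Let $N$ be a common multiple of the order of this group and of the orders of all $u_c$. For $j$ prime to $N$, we have
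$$\mu(c^j)\leq\mu(u_c^j)=\mu(u_c)=\mu(c).$$
Using an inverse of $j$ modulo $N$, we obtain equality. The map $c\mapsto c^j$ is a bijection from the cosets in $H_rh_r^n$ to those in $H_rh_r^{jn}$, so $\kappa^{(r)}_{jn}=\kappa^{(r)}_n$. Every unit modulo $\varpi_r$ lifts to a unit modulo $N$, and the claim follows.

By Lemma 3.2(1), every $\kappa^{(r)}$ is thus constant on each set of integers with given $\gcd(n,m)$ and $|n|_p$. By (6.1), the upper and lower limits of $f_n/\lambda^n$ along such a set differ by at most $1/r$, for every $r$. So the limit exists and satisfies the stated bounds. Finitely many of these sets cover any range in which $\operatorname{ord}_p(n)$ is bounded. ∎

### 6.2 Positivity

**Theorem 6.2.** *There is an $n_0\geq1$ such that $\kappa_n>0$ whenever $n_0\mid n$. If $f$ is an automorphism or a Hénon map, then $\kappa_n>0$ for all $n$.*

*Proof.* By (R3) and Lemma 2.1, the set $U_1$ of Lemma 3.2 contains an isolated periodic point $x$. Let $n_0$ be its period, and let $n$ be a multiple of $n_0$. Choose $r$ at least equal to the multiplicity of $x$ as a fixed point of $f^n$.

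By Lemma 3.2(2), the fibre of $Q_r$ over $x$ is an orbit $qH_r$. Hence $f^nq=qu$ with $u\in H_rh_r^n$, and $\mu(u)\leq r$. It follows that $\kappa_n\geq\kappa_n^{(r)}>0$.

Now let $f$ be an automorphism or a Hénon map, so that $X$ is stable. It suffices to find $x$ as above whose period is a prime $\ell\nmid mp$, since then $\kappa_n=\kappa_{\ell n}>0$ for all $n$.

Let $\mathcal E$ be the set of regular periodic points that lie on a periodic curve, or whose orbit avoids $U_1$. It is invariant and not Zariski dense, so its closure consists of periodic curves and finitely many points. Some iterate of $f$ is therefore the identity on $\mathcal E$. For a large prime $\ell$, every point of $\mathcal E$ fixed by $f^\ell$ is then fixed by $f$.

Along a curve of fixed points of $f$, the eigenvalues of $df$ are $1$ and $\det df$. The determinant is constant along the curve: for an automorphism it is a regular function on a projective curve, and a Hénon map has constant Jacobian. So only finitely many eigenvalues occur at regular fixed points of $f$.

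By Lemma 2.3(1), for large $\ell$ we have $i_y(f^\ell)=i_y(f)$ at all these points, and their total contribution is bounded. By Proposition 2.4, the map $f^\ell$ has a regular fixed point that is neither in $\mathcal E$ nor fixed by $f$. Its orbit contains the required point $x$. ∎

## 7. Zeta function and orbit counting

In this section, we pass to arbitrary ground fields and deduce the results on orbits. Write $P_n$ for the number of orbits of isolated periodic points of length $n$. Möbius inversion and the bound $f_n=O(\lambda^n)$ of [Li, Theorem A] give
$$nP_n=f_n+O(\lambda^{n/2}).\tag{7.1}$$

### 7.1 Arbitrary ground fields

We lift periodic points from finite fields, as in [Fa] and [X1].

**Theorem 7.1.** *Let $f$ be a loxodromic birational surface map over any algebraically closed field $K$. Then $\limsup\frac1n\log f_n=\log\lambda$, and $\zeta_f$ has radius of convergence $1/\lambda$. If $K$ has characteristic $p$ and $f$ is an automorphism or a Hénon map, then $f_n\asymp\lambda^n$ for $n$ prime to $p$, and $P_n>0$ for all large such $n$.*

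*Proof.* Only the lower bounds need proof. Spread out $X$ and $f$ over a regular integral scheme $S$ of finite type over $\mathbf Z$. We may assume that $X_S\to S$ is smooth and projective, and that $f$ is an open immersion on an open set $V_S$ that is dense in every fibre.

The function $s\mapsto\lambda(f_s)$ is lower semicontinuous on $S$ [X1, §4]. So for any $\lambda'\in(1,\lambda)$ there is a closed point $s$ with $\lambda(f_s)>\lambda'$. If $f$ is an automorphism or a Hénon map, then after shrinking $S$ every $f_s$ is of the same kind, and $\lambda(f_s)=\lambda$.

Consider the fixed scheme of $f^n$ in the open set of points whose first $n$ iterates stay in $V_S$. It is locally defined by two equations. At an isolated point of the fibre over $s$, it is therefore quasi-finite and flat over $S$. Over the strict henselisation of $S$ at $s$, distinct such points lie on disjoint finite flat pieces, so they lift to distinct fixed points of $f^n$ over $K$. A lift is isolated for every iterate for which its specialisation is isolated.

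Thus $f_n$ is at least the number of isolated periodic points of $f_s$ that are fixed by $f_s^n$ and have their orbit in $V_s$. The lower bounds now follow from Lemma 2.2 and Theorems 6.1 and 6.2, and the statement about $P_n$ follows from (7.1). Since the $f_n$ are nonnegative, $\zeta_f$ and $\sum f_nz^n$ have the same radius of convergence. ∎

### 7.2 An analogue of Chebyshev's theorem

The passage from fixed points to orbits follows [BCH2]. Here $\mathbf Z/m\times\mathbf Z_p$ plays the role of the detector group of that work.

**Theorem 7.2.** *Over $\overline{\mathbf F}_p$, we have $\pi_f(N)\asymp\lambda^N/N$. If $N\to\infty$ in a fixed class modulo $m$, and $N$ converges in $\mathbf Z_p$ to an element outside $\mathbf Z_{\geq0}$, then $N\pi_f(N)/\lambda^N$ tends to $\sum_{i\geq0}(\lim\kappa_{N-i})\lambda^{-i}$.*

*Proof.* By (7.1),
$$\frac{N\pi_f(N)}{\lambda^N}=\sum_{i=0}^{N-1}\frac{f_{N-i}}{\lambda^{N-i}}\cdot\frac N{N-i}\cdot\lambda^{-i}+o(1).$$
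The $i$-th term is at most $C(i+1)\lambda^{-i}$, which gives the upper bound.

For the lower bound, some $i<2n_0$ makes $N-i$ equal to $n_0$ times an integer prime to $p$. On such integers, $\kappa$ takes only finitely many values, all positive.

Under the last hypothesis, $\gcd(N-i,m)$ and $|N-i|_p$ are eventually constant for each fixed $i\geq0$. The limit formula then follows from Theorem 6.1 by dominated convergence. ∎

## 8. Open problems

We list three questions that the arguments above do not answer.

**Problem 8.1.** *Is $\kappa_n>0$ for all $n$, for every loxodromic birational map?* The proof of Theorem 6.2 breaks down in the presence of a curve of fixed points along which $\det df$ is not constant.

**Problem 8.2.** *Does Theorem A hold without a bound on $\operatorname{ord}_p(n)$?* The bound enters only through Proposition 2.4. Removing it would describe all accumulation points in Theorem C.

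**Problem 8.3.** *How can $\kappa_n$ be computed for a given map?* For example, is $\kappa_n=1$ for $(x,y)\mapsto(y,y^2+1-x)$ over $\overline{\mathbf F}_p$ with $p$ odd?

## References

- **[AM]** M. Artin, B. Mazur, *On periodic points*, Ann. of Math. 81 (1965).
- **[BC]** J. Blanc, S. Cantat, *Dynamical degrees of birational transformations of projective surfaces*, J. Amer. Math. Soc. 29 (2016).
- **[BCH1]** J. Byszewski, G. Cornelissen, M. Houben, *Dynamically affine maps in positive characteristic*, arXiv:1904.04942.
- **[BCH2]** J. Byszewski, G. Cornelissen, M. Houben, *Dynamics of endomorphisms of algebraic groups*, arXiv:2209.00085.
- **[BLS]** E. Bedford, M. Lyubich, J. Smillie, *Distribution of periodic points of polynomial diffeomorphisms of $\mathbf C^2$*, Invent. Math. 114 (1993).
- **[BN]** G. Binyamini, D. Novikov, *Multiplicity operators*, Israel J. Math. 210 (2015).
- **[Br]** A. Bridy, *The Artin–Mazur zeta function of a dynamically affine rational map in positive characteristic*, J. Théor. Nombres Bordeaux 28 (2016).
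- **[ByC]** J. Byszewski, G. Cornelissen, *Dynamics on abelian varieties in positive characteristic*, Algebra Number Theory 12 (2018).
- **[Ca]** S. Cantat, *Invariant hypersurfaces* (2010).
- **[CR]** G. Casale, J. Roques, *Dynamics of rational symplectic mappings and difference Galois theory*, arXiv:0803.3951.
- **[DF]** J. Diller, C. Favre, *Dynamics of bimeromorphic maps of surfaces*, Amer. J. Math. 123 (2001).
- **[ES]** H. Esnault, V. Srinivas, *Algebraic versus topological entropy for surfaces over finite fields*, Osaka J. Math. 50 (2013).
- **[Fa]** N. Fakhruddin, *Questions on self maps of algebraic varieties*, J. Ramanujan Math. Soc. 18 (2003).
- **[Fu]** W. Fulton, *Intersection theory*, 2nd ed., Springer, 1998.
- **[IU]** K. Iwasaki, T. Uehara, *Periodic points for area-preserving birational maps of surfaces*, Math. Z. 266 (2010).
- **[Li]** X. Li, *Counting periodic points of rational self-maps of projective varieties*, arXiv:2611.32875.
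- **[Ma]** Y. Matsuzawa, *Growth of generalized greatest common divisors along orbits of self-rational maps on projective varieties*, arXiv:2507.05027.
- **[SS]** M. Shub, D. Sullivan, *A remark on the Lefschetz fixed point formula for differentiable maps*, Topology 13 (1974).
- **[Va]** Y. Varshavsky, *Intersection of a correspondence with a graph of Frobenius*, arXiv:1405.6381.
- **[X1]** J. Xie, *Periodic points of birational transformations on projective surfaces*, Duke Math. J. 164 (2015); arXiv:1106.1825.
- **[X2]** J. Xie, *Algebraic dynamics and recursive inequalities*, arXiv:2402.12678.
- **[Zi]** R. J. Zimmer, *Ergodic theory and semisimple groups*, Birkhäuser, 1984.
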